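\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\oS}{\overline S}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title{Strong approximations under coupling conditions:\\ the optimal exponent for every polynomial decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real-valued stationary sequences driven by iid innovations, whose dependence is measured by the coefficients $\tilde\delta_p(n)$ obtained by resampling the whole past. If $\tilde\delta_p(n)=O(n^{-\gamma})$ with $1/2<\gamma\le1-1/p$ and the limiting variance is positive, we prove that the best exponent in the strong approximation is the larger of $1/(2+p(2\gamma-1))$ and $(1-\gamma)/(2\gamma)$. We also prove that the rate $o(n^{1/p})$ holds if $\sum n^{-1/p}\tilde\delta_p(n)<\infty$, and that no monotone bound for which this series diverges is sufficient. The upper bounds only require a condition on partial sums, so they apply to the physical dependence measure as well. The main tool is a Gaussian coupling that is compatible with Girsanov's theorem.
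\end{abstract}

\section{Introduction}

Fix $p>2$, and consider centered real-valued variables in $\mathbb L^p$ of the form
\begin{equation}\label{causal}
X_n=f(\ldots,\eps_{n-1},\eps_n),
\end{equation}
where the $\eps_i$ are iid. Put $S_n=X_1+\cdots+X_n$. We say that the strong approximation holds with rate $o(t_n)$ if $n^{-1}\E S_n^2$ has a limit $\sigma^2$ and if, on an extension of the probability space, there are iid variables $N_i$ with law $\mathcal N(0,\sigma^2)$ such that
\[
S_n-(N_1+\cdots+N_n)=o(t_n)\quad\text{a.s.}
\]
The rate $O(t_n)$ is defined likewise. For iid summands, the optimal rate $o(n^{1/p})$ is due to Koml\'os, Major and Tusn\'ady \cite{KMT}.

Two coefficients have been used to extend their theorem to \eqref{causal}. Wu's physical dependence measure $\delta_p(n)$ \cite{Wu05} is the $\mathbb L^p$-norm of the change in $X_n$ when $\eps_0$ is replaced by an independent copy. If all the $\eps_i$ with $i\le0$ are replaced, we get a variable $X_n^*$ and the coefficient $\tilde\delta_p(n)=\|X_n-X_n^*\|_p$. Berkes, Liu and Wu \cite{BLW} reached the rate $o(n^{1/p})$ under a polynomial decay of $\delta_p$. Cuny, Dedecker and Merlev\`ede \cite{CDM} reached it when $\tilde\delta_p(n)=O(n^{-\gamma})$ with
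\[
\gamma>\kappa(p)=\frac{(p-2)\sqrt{p^2+12p+4}+p^2+4p-4}{8p}.
\]
This threshold exceeds $1-1/p$ and grows like $p/4$. Couplings in $\mathbb L^1$ and $\mathbb L^\infty$ are treated in \cite{CDM2}, and slower rates under a slower decay of $\delta_p$ are given in \cite{KW}.

The closest work is the recent paper of Li and Wu \cite{LW}, which also covers vector-valued and two-sided shifts. They obtain the rate $o(n^{1/p})$ under
\begin{equation}\label{LWcond}
\sum_{n\ge1}n^{1/2-1/p}\delta_p(n)<\infty ,
\end{equation}
and show that the power cannot be lowered. Since $\delta_p\le2\tilde\delta_p$, this covers $\gamma>3/2-1/p$. If only $\sum n^\chi\delta_p(n)<\infty$ with $0<\chi<1/2-1/p$, they obtain the rate $o(n^{1/2-\chi})$, which is optimal when $\sigma=0$ is allowed. For $\sigma>0$ they place the best exponent between $1/(2+2p\chi)$ and $1/2-\chi$, and leave its value open \cite[Remark 2.6]{LW}.

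In this paper we determine the best exponent under the hypothesis $\tilde\delta_p(n)=O(n^{-\gamma})$, for every $p>2$ and every $\gamma>1/2$. When $\sigma>0$ it is
\[
\max\Big\{\frac1p\,,\ \frac1{2+p(2\gamma-1)}\,,\ \frac{1-\gamma}{2\gamma}\Big\}.
\]
The three terms come from large values of the summands, from rare periods of drift, and from the slow convergence of $n^{-1}\E S_n^2$. We also find the exact summability condition on $\tilde\delta_p$ for the rate $o(n^{1/p})$. The upper bounds contain the theorems of \cite{CDM} and the real-valued causal case of \eqref{LWcond}. In that case they also settle the question of Li and Wu (Section \ref{physical}).

As in \cite{BLW,LW}, we start with finite-memory approximations and truncations. What remains after these operations is too large to be neglected. However, it is adapted, and most of it can be treated as a drift and removed by a change of measure. This requires a Gaussian coupling that survives such a change. We build one by applying predictable orthogonal transformations to the Brownian motion of the Skorokhod embedding (see the Appendix). Both the one-sided form of \eqref{causal} and the fact that $X_n$ is real-valued are used.

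Below, $\D=\{1,2,4,\ldots\}$. We write $a\ll b$ for $a\le Cb$, where $C$ may depend on $p$ and on the process but not on the running indices, and $a\asymp b$ if also $b\ll a$.

\section{Main results}\label{main}

Let $(X_j,\eps_j)_{j\in\Z}$ be a strictly stationary sequence in $\R^2$. Assume that $X_0$ is centered and in $\mathbb L^p$, and that $\eps_{j+1}$ is independent of $(X_i,\eps_i)_{i\le j}$. Define
\[
\Delta_p(n)=\|S_n-\E(S_n\mid\eps_1,\ldots,\eps_n)\|_p .
\]
For \eqref{causal}, Jensen's inequality gives
\begin{equation}\label{compare}
\Delta_p(n)\le\Big\|\sum_{k=1}^n(X_k-X_k^*)\Big\|_p\le\sum_{k=1}^n\tilde\delta_p(k).
\end{equation}
Theorems \ref{th1} and \ref{th2} hold both for $(X_j)_{j\ge1}$ and for $(X_{-j})_{j\ge1}$. They therefore cover the two other models of \cite{CDM}. The first is $f(\eps_n,\eps_{n+1},\ldots)$, a time reversal of \eqref{causal}. The second is that of stationary random iterates $X_n=h(\eps_n,W_{n-1})$, $W_n=F(\eps_n,W_{n-1})$. There \eqref{compare} holds with $X_k^*$ computed from an independent copy of $W_0$.

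Taking real innovations is no restriction. The countably many variables $\E(S_n\mid\eps_1,\ldots,\eps_n)$ depend on each $\eps_j$ only through one fixed real function of it. After this replacement, a stationary sequence indexed by $j\ge1$ extends to $\Z$.

\begin{Theorem}\label{th1}
Assume that
\begin{equation}\label{MW}
\sum_{n\in\D}n^{-1/p}\Delta_p(n)<\infty .
\end{equation}
Then the strong approximation holds with rate $o(n^{1/p})$. In particular this is so if $\sum_{n\ge1}n^{-1/p}\tilde\delta_p(n)<\infty$.
\end{Theorem}

Condition \eqref{MW} has the form of the criterion of Maxwell and Woodroofe \cite{MW}. For slower decay, set
\[
\rho_1=\frac1{2+p(2\gamma-1)},\qquad\rho_2=\frac{1-\gamma}{2\gamma},\qquad\rho=\max(\rho_1,\rho_2).
\]

\begin{Theorem}\label{th2}
Let $1/2<\gamma\le1-1/p$. Assume that $\Delta_p(n)\ll n^{1-\gamma}$, as is the case if $\tilde\delta_p(n)\ll n^{-\gamma}$. Then $n^{-1}\E S_n^2$ has a limit $\sigma^2$, and the strong approximation holds with rate
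\[
O\big(n^\rho(\log n)^{12}\big)\ \text{ if }\sigma>0,\qquad o\big(n^{1-\gamma}(\log n)^2\big)\ \text{ if }\sigma=0 .
\]
\end{Theorem}

The next theorem shows that these results are sharp. All its examples are of the form \eqref{causal} and belong to $\mathbb L^p$.

\begin{Theorem}\label{th3}
{\rm (a)} Let $(d_n)$ be positive and non-increasing, with $\sum n^{-1/p}d_n=\infty$. There is a process with $\tilde\delta_p(n)\le d_n$ and $0<\sigma<\infty$ for which the rate $O(n^{1/p})$ fails.

{\rm (b)} Let $1/2<\gamma\le1-1/p$. There is a process with $\tilde\delta_p(n)\ll n^{-\gamma}$ and $\sigma>0$ for which the rate $O(n^\rho(\log n)^{-p/2})$ fails. There is also one with $\sigma=0$ for which the rate $o(n^{1-\gamma})$ fails.
\end{Theorem}

\begin{remark}
One has $\rho=\rho_1$ exactly when $\gamma\ge1-2/p$, and $\rho<1-\gamma$ as soon as $\gamma<1-1/p$. So a positive variance improves the exponent in the whole subcritical range. We do not determine the best power of the logarithm in Theorem \ref{th2}.
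\end{remark}

\section{Applications}

\subsection{The physical dependence measure}\label{physical}

For \eqref{causal}, expand $S_n-\E(S_n\mid\eps_1,\ldots,\eps_n)$ into martingale differences by revealing $\eps_0,\eps_{-1},\ldots$ in turn. The difference attached to $\eps_{-i}$ has norm at most $\sum_{k=1}^n\delta_p(k+i)$. By the inequalities of Burkholder and Minkowski,
\[
\Delta_p(n)\ll\sum_{j\ge1}\sqrt{\min(j,n)}\ \delta_p(j).
\]
Hence \eqref{LWcond} implies \eqref{MW}. If $\sum_{j\ge n}\delta_p(j)\ll n^{-\chi}$ with $0<\chi\le1/2-1/p$, then Theorem \ref{th2} applies with $\gamma=1/2+\chi$. For $\sigma>0$ it replaces the exponent $1/2-\chi$ of \cite{LW} by
\[
\max\Big\{\frac1{2+2p\chi}\,,\ \frac{1-2\chi}{2+4\chi}\Big\}.
\]
The first term is the lower bound of \cite[Remark 2.6]{LW}. The second is a lower bound too, by the Gaussian example of Section \ref{lower}. It corresponds to the threshold that Li and Wu found for linear processes \cite[Theorem 2.20]{LW}.

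\subsection{Functions of linear processes}

Let $X_n$ be the centered version of $g(\sum_{i\ge0}c_i\eps_{n-i})$. Assume that $\eps_0\in\mathbb L^p$, that $g$ is H\"older of order $\beta\le1$, and that $c_i=O(i^{-a})$ with $a>1$. Burkholder's inequality gives $\tilde\delta_p(n)\ll n^{-\beta(a-1/2)}$. The rate $o(n^{1/p})$ thus holds if
\[
a>\frac12+\frac{1-1/p}{\beta}.
\]
For comparison, \cite{CDM} requires $a>1/2+\kappa(p)/\beta$, and the bound $\delta_p(n)\ll n^{-a\beta}$ yields \eqref{LWcond} for $a>(3/2-1/p)/\beta$. Our condition improves on the first for all $\beta$, and on the second for $\beta<1$.

\subsection{Dilating endomorphisms of the torus}

Let $\theta$ be a dilating endomorphism of a torus, and let $h\in\mathbb L^p$ be centered, with $\mathbb L^p$-modulus of continuity $\omega$. By \cite[Section 3.2]{CDM}, $(h\circ\theta^n)$ is distributed as a sequence $f(\eps_n,\eps_{n+1},\ldots)$ with $\tilde\delta_p(n)\ll\omega(Cq^n)$ for some $q<1$. The rate $o(n^{1/p})$ therefore holds if
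\[
\int_0^{1/2}\frac{\omega(t)}{t\,|\log t|^{1/p}}\,dt<\infty .
\]
Theorem \ref{th2} applies when $\omega(t)\ll|\log t|^{-\gamma}$ with $1/2<\gamma\le1-1/p$.

\section{Proof of the results}

From here on, $m$, $n$ and $L$ denote elements of $\D$, and sums over these letters run over $\D$. For a sequence $Y$, put $S_k(Y)=Y_1+\cdots+Y_k$ and $\oS_k(Y)=\max_{i\le k}|S_i(Y)|$.

Using independent uniform variables, we can write each $\eps_j$ as a function of a standard normal variable, and take the latter as the innovation. This does not change $\Delta_p$. Adding independent Brownian bridges, we may thus assume that $\eps_j=W(j)-W(j-1)$, where $W$ is a Brownian motion for the filtration $(\F_t)$ generated by the $X_j$, $j\le t$, and the increments of $W$ up to time $t$. We augment this filtration in the usual way.

An \emph{$m$-factor} is a centered sequence $Y_j=y(\eps_{j-m+1},\ldots,\eps_j)$. Its Gordin decomposition \cite{Go} is
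\[
Y_j=D_j+g_{j-1}-g_j,\qquad g_j=\sum_{i=1}^{m-1}\E(Y_{j+i}\mid\F_j),
\]
where $D$ is an $m$-factor and a sequence of martingale differences. Put $s(Y)=\|D_0\|_2=\lim k^{-1/2}\|S_k(Y)\|_2$. For $q\ge2$ we have
\begin{gather}
\|\oS_k(Y)\|_2\ll\sqrt{km}\,\|Y_0\|_2,\qquad s(Y)\ll\sqrt m\,\|Y_0\|_2,\qquad\Big\|\max_{0\le j\le m}|g_j|\Big\|_q\ll m\|Y_0\|_q,\label{factor}\\
\|\oS_L(Y)\|_q\ll\sqrt{Lm}\,\|Y_0\|_2+m(L/m)^{1/q}\|Y_0\|_q\qquad(L\ge m).\label{rosenthal}
\end{gather}
For the partial sums, split the indices into residue classes modulo $m$ and apply the inequalities of Doob and Rosenthal to each class. For $g$, apply Doob's inequality to $\E(|Y_1|+\cdots+|Y_{2m}|\mid\F_j)$.

Both upper bounds rest on the following proposition. Note that the sequence $h$ is only required to be adapted.

\begin{Proposition}\label{key}
Let $\sigma>0$. There are $C$ and $n_0$, depending only on $\sigma$, with the following property. Let $n\ge n_0$, $L\le n$ and $1\le\tau\le\sqrt n/(\log n)^4$. Let $A=\sum_{m\le L}Y^m$, where $Y^m$ is an $m$-factor bounded by $2\tau/m$, and assume that $s=s(A)$ satisfies $|s-\sigma|\le\sigma/2$. Let $h_j$ be $\F_j$-measurable, and put $\|h\|^2=\sum_{j=1}^n\E h_j^2$. Then, on an extension, there are iid variables $N_1,\ldots,N_n$ with law $\mathcal N(0,\sigma^2)$, independent of $\F_0$, such that
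\begin{multline*}
\P\Big(\oS_n(A+h-N)>C\tau(\log n)^6+C|s-\sigma|\sqrt{L\log n}\Big)\\
\le C\big(\|h\|+|s-\sigma|\sqrt{n/L}+n^{-1}\big).
\end{multline*}
\end{Proposition}

\subsection{Proof of Proposition \ref{key}}

\emph{Step 1: the bracket.} Put $\tau_1=4\tau(1+\log_2n)$. In the Gordin decomposition of $A$ we have $|g_j|\le\tau_1/2$ and $|D_j|\le2\tau_1$. Let $M_k=S_k(D)$. Resampling the $\eps_i$, $i\le0$, affects $Y^m_j$ only for $j<m$. So it changes $S_k(A)$ by at most $\tau_1$, and $M_k$ by at most $3\tau_1$. The resampled variable is independent of $\F_0$ and has variance $s^2k$. Hence
\begin{equation}\label{condvar}
\big|\E(M_k^2\mid\F_0)^{1/2}-s\sqrt k\big|\le3\tau_1\quad\text{a.s.}
\end{equation}
Set $M_t=\E(M_k\mid\F_t)$ for $0\le t\le k$. This martingale is continuous, since $M_k$ is a function of the increments of $W$. By the ergodic theorem, $\langle M\rangle_t\to\infty$.

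For $I=(a,a+k]$, put $\xi(I)=\langle M\rangle_{a+k}-\langle M\rangle_a-s^2k$ and $\eta(I)=\E(\xi(I)\mid\F_a)$. Let $l\in\D\cap[\tau_1^2,2\tau_1^2)$. By \eqref{condvar}, $|\eta(I)|\ll\tau_1\sqrt k$ for $k\ge l$. Moreover $\E(\langle M\rangle_l-\langle M\rangle_t\mid\F_t)\le C\tau_1^2$ for $0\le t\le l$. The energy inequality then gives $\E\langle M\rangle_l^q\le q!\,(C\tau_1^2)^q$ for every integer $q\ge1$. Thus $\|\xi(I)\|_q\ll q\tau_1^2$ when $k=l$.

Now let $k\in\D$ with $l\le k\le n$. We use a dyadic decomposition in the manner of \cite{PUW}. Bisect $I$ repeatedly, down to length $l$. Set $\zeta(I')=\xi(I')-\eta(I')$ for the intervals $I'$ of length $l$. For a longer interval $I'$, with halves $I'_1$ and $I'_2$, set $\zeta(I')=\eta(I'_1)+\eta(I'_2)-\eta(I')$. Then $\xi(I)=\eta(I)+\sum_{I'}\zeta(I')$, and the $\zeta(I')$ of a given length are martingale differences. Burkholder's inequality, whose constant is at most $q$, yields
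\[
\|\xi(I)\|_q\ll q(q+\log n)\,\tau_1\sqrt k\qquad(q\ge2).
\]
By binary expansion, this extends to all multiples $k\le n$ of $l$. Take $q=\lceil4\log n\rceil$ and apply Markov's inequality. We get an event $\Omega_1$, of probability at least $1-1/n$, on which
\[
|\xi(I)|\le C_1\tau_1(\log n)^2\sqrt{|I|}
\]
for every $I\subset(0,n]$ whose endpoints are multiples of $l$.

\emph{Step 2: embedding.} Choose $b\in\D$ with $b\ge l$ and $b\asymp\tau^2(\log n)^6$, such that
\[
C_1\tau_1(\log n)^2\sqrt b\le u:=s^2b/10 .
\]
For large $n$, $J=n/b$ is at least $2$. By the Dambis--Dubins--Schwarz theorem \cite[V.1.6]{RY}, $M_t=\beta(\langle M\rangle_t)$, where $\beta$ is a Brownian motion for the time-changed filtration $(\mathcal G_v)$. Recall that $E\cap\{\langle M\rangle_t\le v\}\in\mathcal G_v$ for every $E\in\F_t$. Define
\[
\HH_i=\mathcal G_{(i+1)u},\qquad G_i=\frac{\beta((i+1)u)-\beta(iu)}{\sqrt u},\qquad T_j=\Big\lceil\frac{\langle M\rangle_{jb}}u\Big\rceil .
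\]
Then $\F_0\subset\HH_0$ and $\{T_j=i\}\in\HH_{i-1}$. On $\Omega_1$, the sequence $(T_j)_{j\le J}$ is regular in the sense of \eqref{regular} below.

For $i\ge1$, let $\mu_i=u^{-1/2}(S_{jb}(h)-S_{(j-1)b}(h))$ if $j$ is the smallest index in $\{1,\ldots,J\}$ with $T_j=i$, and let $\mu_i=0$ if there is none. This variable is $\HH_{i-1}$-measurable, and $\sum\mu_i^2\le10s^{-2}\sum_{j\le n}h_j^2$.

Let $k\le n$ and $j=\lfloor k/b\rfloor$. On $\Omega_1$,
\begin{multline*}
\Big|S_k(A+h)-\sqrt u\sum_{i\le T_j}(G_i+\mu_i)\Big|\\
\le\tau_1+|\beta(u)|+\big|\beta(\langle M\rangle_k)-\beta((T_j+1)u)\big|+\Big(b\sum_{i\le n}h_i^2\Big)^{1/2}.
\end{multline*}
The two times in the third term are $O(n)$ and differ by at most $13u$. So, outside an event of probability $O(\|h\|+1/n)$, the right-hand side is $O(\sqrt{b\log n})$ for all $k$.

Apply Proposition \ref{walk} of the Appendix with $x=C(\log n)^{5/2}$, and interpolate the resulting Gaussian walk by independent bridges. Since $10u=s^2b$, we obtain a standard Brownian motion $B'$ on $[0,n]$, independent of $\F_0$, such that
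\[
\max_{k\le n}|S_k(A+h)-sB'(k)|\ll\sqrt b\,(\log n)^{5/2}\ll\tau(\log n)^6
\]
outside an event of probability $O(\|h\|+1/n)$.

\emph{Step 3: the variance.} The increments of $sB'$ over the intervals $((i-1)L,iL]$ have joint law $\mathcal N(0,s^2L)^{\otimes n/L}$. By Pinsker's inequality, this law is within $C|s-\sigma|\sqrt{n/L}$ of $\mathcal N(0,\sigma^2L)^{\otimes n/L}$ in total variation. Couple the two maximally, using independent randomness. Let $\sigma B''$ have the new increments, with $B''$ having the same bridges as $B'$ on these intervals. Then $B''$ is a standard Brownian motion independent of $\F_0$. When the increments agree, $sB'-\sigma B''$ is $s-\sigma$ times the bridges. These are $O(\sqrt{L\log n})$ with probability at least $1-1/n$. Take $N_j=\sigma(B''(j)-B''(j-1))$. \hfill$\square$

\subsection{Reductions common to Theorems \ref{th1} and \ref{th2}}

\emph{Gluing.} Let $t_n$ be the rate to be proved. It suffices to construct, for each large $n\in\D$, iid variables $N_1,\ldots,N_n$ with law $\mathcal N(0,\sigma^2)$, independent of $\F_0$, in such a way that
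\begin{equation}\label{goal}
\sum_n\P\big(\oS_n(X-N)>ct_n\big)<\infty .
\end{equation}
This is needed for every $c>0$ for a rate $o(t_n)$, and for some $c$ for a rate $O(t_n)$.

Indeed, keeping its joint law with $(X_j)_{j\le n}$, we can realize the $n$-th Gaussian vector as a function of $(X_j)_{j\le n}$ and of an independent uniform variable. Translate this construction to the block $[n,2n)$, or to $(-2n,-n]$ for the reversed sequence, with a new uniform variable for each block. Each Gaussian vector is then independent of all those attached to blocks on its left, so they are mutually independent. The Borel--Cantelli lemma and the geometric growth of $t_n$ along $\D$ complete the argument.

\emph{Decomposition into factors.} For an interval $I$, put $F(I)=\E(\sum_{j\in I}X_j\mid\eps_j,\,j\in I)$. Let $V_j^1=F(\{j\})$ and, for $m\ge2$,
\[
V_j^m=\frac1m\Big(F\big((j-m,j]\big)-F\big((j-m,j-m/2]\big)-F\big((j-m/2,j]\big)\Big).
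\]
This is an $m$-factor. By Jensen's inequality, $\|V_0^m\|_p\le a_m$, where $a_1=\|X_0\|_p$ and $a_m=2\Delta_p(m/2)/m$. In Theorem \ref{th1} the numbers $\alpha_m=m^{1-1/p}a_m$ are summable. In Theorem \ref{th2}, $a_m\ll m^{-\gamma}$. In both cases $\sum\sqrt m\,a_m<\infty$.

Set $V=\sum_mV^m$. Define $(R_k)_{k\in\Z}$ by $R_0=0$ and $R_k-R_{k-1}=X_k-V_k$.

\begin{Lemma}\label{remainder}
For $n\in\D$, $\ \|R_n\|_p\ll\sum_m\min(m,n)\,a_m$.
\end{Lemma}

\noindent{\bf Proof.} Fix $v\in\{0,\ldots,n-1\}$, and consider the intervals $(v+im,v+(i+1)m]$, $i\in\Z$, $m\le n$, that are contained in $(0,n]$. The maximal ones partition $(0,n]$, and there are at most two of each length. So the sum of the $F(I)$ over the maximal intervals is within $2\sum_{m\le n}\Delta_p(m)=2\sum_{m\le n}ma_{2m}$ of $S_n$ in $\mathbb L^p$. By telescoping, this sum equals
\[
\sum_{m\le n}\ \sum_{m\le j\le n,\ j\equiv v\ ({\rm mod}\ m)}mV_j^m .
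\]
Its average over $v$ is $\sum_{m\le n}\sum_{j=m}^nV_j^m$, which is within $\sum_m\min(m,n)a_m$ of $S_n(V)$. \hfill$\square$

\medskip

Therefore $\sum_nn^{-1/p}\|R_n\|_p<\infty$ in Theorem \ref{th1}, and $\|R_n\|_p\ll n^{1-\gamma}$ in Theorem \ref{th2}. By binary expansion, $\|R_k\|_2=o(\sqrt k)$ along all integers, and
\begin{equation}\label{chain}
\max_{0\le k\le n}|R_k|\le\sum_{m\le n}\ \max_{1\le i\le n/m}|R_{im}-R_{(i-1)m}| .
\end{equation}
Let $D^m$ and $g^m$ be the terms of the Gordin decomposition of $V^m$. By \eqref{factor}, $\sum_mD^m_0$ converges in $\mathbb L^2$, and $k^{-1/2}\|g_0^m-g_k^m\|_2\ll\sqrt m\,a_m$. Dominated convergence shows that $k^{-1/2}\|S_k\|_2$ tends to $\sigma=\|\sum_mD_0^m\|_2$.

\emph{The degenerate case.} If $\sigma=0$, then $S_k(V)=\sum_m(g_0^m-g_k^m)$. So $\oS_n(V)\le\sum_mH_n^m$, where $H_n^m=\max_{k\le n}|g_0^m-g_k^m|$. By \eqref{factor} and Doob's inequality,
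\begin{equation}\label{degenerate}
\|H_n^m\|_2\ll\sqrt{nm}\,a_m\quad(n<m),\qquad H_n^m\le2\max_{1\le i\le n/m}\zeta_i^m\quad(n\ge m).
\end{equation}
Here the variables $\zeta_i^m=\max_{(i-1)m\le k\le im}|g_k^m|$ have the same law for all $i$, and $\|\zeta_i^m\|_p\ll ma_m$.

\emph{Truncation.} If $\sigma>0$, we shall choose $\tau$ and $L$ as functions of $n$. For $m\le L$, let $Y^m$ be the centered version of $V^m\one_{\{|V^m|\le\tau/m\}}$. For $m>L$, let $Y^m=0$. Put $A=\sum Y^m$, $Z^m=V^m-Y^m$ and $z_m=\|Z_0^m\|_2$. With $s=s(A)$, Markov's inequality and \eqref{factor} give
\begin{equation}\label{trunc}
z_m^2\le a_m^p(m/\tau)^{p-2}\ \ (m\le L),\qquad z_m\le a_m\ \ (m>L),\qquad|s-\sigma|\ll\sum_m\sqrt m\,z_m .
\end{equation}

\subsection{Proof of Theorem \ref{th1}}

Let $r=2p$. For nonnegative variables $\xi=(\xi_n)_{n\in\D}$, define
\[
\|\xi\|_*=\inf\Big\{\Big(\sum_n\E(\xi_n')^r\Big)^{1/r}+\sum_n\E\xi_n''\ :\ \xi_n\le\xi_n'+\xi_n'',\ \ \xi_n',\xi_n''\ge0\Big\}.
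\]
This functional is countably subadditive. If it is finite, then $\sum_n\P(\xi_n>c)<\infty$ for every $c>0$. If $\|\zeta\|_p\le a$, Fubini's theorem gives
\begin{equation}\label{fubini}
\sum_{\ell\in\D}\ell^{1-r/p}\,\E|\zeta|^r\one_{\{|\zeta|\le a\ell^{1/p}\}}\ll a^r,\qquad\sum_{\ell\in\D}\ell^{1-1/p}\,\E|\zeta|\one_{\{|\zeta|>a\ell^{1/p}\}}\ll a .
\end{equation}
Splitting at the level $a(n/m)^{1/p}$, we deduce that, if the $\zeta_i$ are distributed as $\zeta$,
\begin{equation}\label{maxima}
\Big\|\Big(\one_{\{n\ge m\}}\,n^{-1/p}\max_{1\le i\le n/m}|\zeta_i|\Big)_n\Big\|_*\ll am^{-1/p}.
\end{equation}
Together with \eqref{chain}, this shows that $\|(n^{-1/p}\max_{k\le n}|R_k|)_n\|_*<\infty$. It remains to prove \eqref{goal} with $V$ in place of $X$.

\emph{The case $\sigma=0$.} For $n<m$, \eqref{degenerate} gives $n^{-1/p}\E H_n^m\ll\alpha_m(n/m)^{1/2-1/p}$. For $n\ge m$ we use \eqref{maxima}. Thus $\|(n^{-1/p}H_n^m)_n\|_*\ll\alpha_m$, and we conclude by summing over $m$.

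\emph{The case $\sigma>0$.} Fix $\lambda$ with $p/(2p-2)<\lambda<1$. Take $L\le n^\lambda<2L$ and $\tau=L^{1/p}$. Since $(\alpha_m)$ is bounded, \eqref{trunc} gives
\begin{equation}\label{zm}
\sqrt m\,z_m\ll\alpha_mL^{1/p-1/2}\ \text{ for all }m,\qquad|s-\sigma|\ll L^{1/p-1/2}.
\end{equation}
Let $Z=V-A$, and take as drift the moving average $h_j=L^{-1}\sum_{i=0}^{L-1}Z_{j-i}$. By \eqref{factor} and \eqref{zm}, $\|h_j\|_2\ll L^{1/p-1}$. Hence
\[
\|h\|+|s-\sigma|\sqrt{n/L}\ll\sqrt n\,L^{1/p-1},
\]
which decays like a power of $n$. Proposition \ref{key} therefore gives $\oS_n(A+h-N)\ll L^{1/p}(\log n)^6=o(n^{1/p})$, outside events whose probabilities are summable.

To bound $Z-h$, define
\[
\Gamma_n(Y)=\max_{-1\le i<n/L}\ \max_{1\le k\le L}|Y_{iL+1}+\cdots+Y_{iL+k}| .
\]
The variable $S_k(Z-h)$ is the average over $0\le i<L$ of $\sum_{k-i<j\le k}Z_j-\sum_{-i<j\le0}Z_j$. So $\oS_n(Z-h)\le6\sum_m\Gamma_n(Z^m)$, and it suffices to show that
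\begin{equation}\label{last}
\big\|\big(n^{-1/p}\Gamma_n(Z^m)\big)_n\big\|_*\ll\alpha_m .
\end{equation}
For those $n$ with $L<m$, we have
\[
n^{-1/p}\|\Gamma_n(Z^m)\|_p\ll L^{1-1/p}a_m=\alpha_m(L/m)^{1-1/p}.
\]
These bounds sum to $O(\alpha_m)$, because each value of $L$ occurs for at most two values of $n$.

For those $n$ with $L\ge m$, put $\ell=n/m$. Split $V^m\one_{\{|V^m|>\tau/m\}}$ according to whether $|V^m|\le a_m\ell^{1/p}$ or not, and center both parts. This gives $Z^m=Z'+Z''$. First,
\[
n^{-1/p}\E\Gamma_n(Z'')\ll m^{1-1/p}\ell^{1-1/p}\,\E|V_0^m|\one_{\{|V_0^m|>a_m\ell^{1/p}\}},
\]
which sums to $O(\alpha_m)$ by \eqref{fubini}. Next, $\|Z_0'\|_2$ satisfies the bound given for $z_m$ in \eqref{zm}. Applying \eqref{rosenthal} to each of the $n/L+1$ blocks, we get
\[
n^{-1/p}\|\Gamma_n(Z')\|_r\ll\alpha_m(L/n)^{1/p-1/r}+m^{1-1/p}\ell^{1/r-1/p}\big\|V_0^m\one_{\{|V_0^m|\le a_m\ell^{1/p}\}}\big\|_r .
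\]
By \eqref{fubini}, the $r$-th powers sum to $O(\alpha_m^r)$. This proves \eqref{last}. \hfill$\square$

\subsection{Proof of Theorem \ref{th2}}

If $\sigma=0$, then \eqref{chain} and \eqref{degenerate} give
\[
\|\oS_n(X)\|_2\ll\sum_{m\le n}(n/m)^{1/p}m^{1-\gamma}+\sum_{m>n}\sqrt{nm}\,m^{-\gamma}\ll n^{1-\gamma}\log n ,
\]
and \eqref{goal} follows from Chebyshev's inequality.

Assume now that $\sigma>0$. Take $\tau=n^\rho(\log n)^6$ and $L\le\tau\sqrt n<2L$, and put $\epsilon=(\log n)^{-3}$. Since $\rho<1/2$, we have $\tau^2<L\le n$ for large $n$. Define
\[
\phi(x)=x^{-\gamma}\big(x^{1-\gamma}/\tau\big)^{p/2-1}.
\]
By \eqref{trunc}, $z_m\ll\phi(m)$ for $m\le L$. We claim that
\begin{equation}\label{levels}
\sqrt{nm}\,\phi(m)\le\epsilon\tau\ \ (m\le\tau^2),\qquad\sqrt n\,\phi(m)\le\epsilon\ \ (\tau^2<m\le L),\qquad\sqrt n\,L^{-\gamma}\ll\epsilon .
\end{equation}
Indeed, $n\phi(\tau^2)^2=n\tau^{-1/\rho_1}\le\epsilon^2$, and $\sqrt x\,\phi(x)$ is non-decreasing because $p(1-\gamma)\ge1$. This gives the first bound. Next, $y=(n^{\rho_2}/\tau)^\gamma$ is at most $\epsilon$, and
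\[
\sqrt n\,(\tau\sqrt n)^{-\gamma}=y,\qquad\sqrt n\,\phi(\tau\sqrt n)=y^{p/2}.
\]
Since $\phi$ is monotone, the other two bounds follow.

\emph{The sequences $Z^m$.} By \eqref{factor} and \eqref{levels}, the sum of those with $m\le\tau^2$ has partial sums bounded by $\tau$ up to time $n$, outside an event of probability $O(\epsilon^2\log^2n)$. We put those with $m>\tau^2$ into the drift $h$. Their contribution to $\|h\|$ is at most $\sqrt n\sum_{m>\tau^2}z_m\ll\epsilon\log n$. Also, by \eqref{trunc} and \eqref{levels},
\[
|s-\sigma|\ll\epsilon\log n\,\sqrt{L/n}.
\]

\emph{The remainder $R$.} Let $\bar R_k^m=m^{-1}\sum_{i=0}^{m-1}R_{k-i}$, and
\[
Q_k^m=\bar R_k^m-\bar R_k^{2m}=\frac1{2m}\sum_{i=0}^{m-1}(R_{k-i}-R_{k-i-m}).
\]
Then $R_k=\bar R_k^L+\sum_{m<L}Q_k^m$. Each sequence $Q^m$ is stationary and adapted, with
\[
\|Q_0^m\|_p\le\|R_m\|_p\ll m^{1-\gamma},\qquad\|Q_1^m-Q_0^m\|_p\le\|R_m\|_p/m\ll m^{-\gamma}.
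\]
We put the increments $(R_k-R_{k-L})/L$ of $\bar R^L$ into $h$. They add $O(\sqrt n\,L^{-\gamma})=O(\epsilon)$ to $\|h\|$.

For $m\le\tau^2$, we have $\|\max_{0\le k\le m}|Q_k^m|\|_p\ll m^{1-\gamma}$, so that
\[
\P\Big(\max_{0\le k\le n}|Q_k^m|>\tau\Big)\ll\frac nm\Big(\frac{m^{1-\gamma}}\tau\Big)^p=\frac{nm\,\phi(m)^2}{\tau^2}\le\epsilon^2 .
\]
For $\tau^2<m<L$, let $\psi(x)={\rm sign}(x)(|x|-\tau)_+$. Then $|Q_k^m-\psi(Q_k^m)|\le\tau$. The function $\psi$ is $1$-Lipschitz and vanishes on $[-\tau,\tau]$, so H\"older's inequality gives
\[
\|\psi(Q_1^m)-\psi(Q_0^m)\|_2\le\|Q_1^m-Q_0^m\|_p\,\big(2\,\P(|Q_0^m|>\tau)\big)^{1/2-1/p}\ll\phi(m).
\]
We put the increments of $\psi(Q^m)$ into $h$. Each such $m$ adds $O(\epsilon)$ to $\|h\|$.

\emph{Conclusion.} We have built an adapted sequence $h$ with $\|h\|\ll(\log n)^{-2}$, such that $\oS_n(X-A-h)\ll\tau\log n$ outside an event of probability $O((\log n)^{-4})$. Moreover $|s-\sigma|\sqrt{n/L}\ll(\log n)^{-2}$ and $|s-\sigma|\sqrt{L\log n}\ll L/\sqrt n\le\tau$. By Proposition \ref{key},
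\[
\P\big(\oS_n(X-N)>C\tau(\log n)^6\big)\ll(\log n)^{-2},
\]
which is summable over $\D$. \hfill$\square$

\subsection{Proof of Theorem \ref{th3}}\label{lower}

In this subsection the indices are no longer dyadic, and $(\xi_j)$ is an iid standard normal sequence. We use two known kinds of obstruction: increments that are too large, as in \cite{CDM2,LW}, and a deficit of quadratic variation, as in \cite{LW}.

\emph{Rare periods of drift.} Take integers $n_\nu\ge2m_\nu$ with $n_\nu\to\infty$, and numbers $c_{\nu,i}\ge0$. Let the $\eta_{\nu,j}$ be independent of each other and of $\xi$, symmetric, with values in $\{-1,0,1\}$ and $\P(\eta_{\nu,j}\ne0)=1/n_\nu$. Set
\[
X_j=\xi_j+\sum_\nu X_j^\nu,\qquad X_j^\nu=\sum_{i=1}^{m_\nu}c_{\nu,i}\,\eta_{\nu,j-i},\qquad J_\nu=\sum_{i=1}^{m_\nu}c_{\nu,i}.
\]
The covariances are nonnegative, and their sum is $\sigma^2=1+\sum J_\nu^2/n_\nu$. Since $m_\nu\le n_\nu$, the inequalities of Rosenthal and H\"older give
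\begin{equation}\label{example}
\tilde\delta_p(l)\ll\sum_\nu\Big(\frac1{n_\nu}\sum_{l\le i\le m_\nu}c_{\nu,i}^p\Big)^{1/p}.
\end{equation}
The same bound with $l=1$ controls $\|X_0-\xi_0\|_p$.

Consider the seminorm $\Lambda(x)=\max_{0\le k\le n_\nu-m_\nu}|x_{k+1}+\cdots+x_{k+m_\nu}|$. With probability at least $1/32$, exactly one of the $\eta_{\nu,j}$ with $-m_\nu<j<n_\nu$ is nonzero, and its index lies in $[0,n_\nu-m_\nu]$. On this event $\Lambda(X^\nu)\ge J_\nu$. As $X-X^\nu$ is symmetric and independent of $X^\nu$, we get $\P(\Lambda(X)\ge J_\nu)\ge1/64$. On the other hand, $\Lambda(N)=O_\P(\sqrt{m_\nu\log n_\nu})$. So if $J_\nu/\sqrt{m_\nu\log n_\nu}\to\infty$, every coupling satisfies
\[
\liminf_\nu\P\big(\oS_{n_\nu}(X-N)\ge J_\nu/4\big)\ge1/64 .
\]
This excludes any eventually increasing rate $O(t_n)$ with $t_{n_\nu}=o(J_\nu)$.

\emph{Proof of} (a). We may assume that $d_n\to0$, since otherwise we can replace $d_n$ by $n^{1/p-1}\inf_kd_k$. For $2^k\le i<2^{k+1}$, put $b_i=2^{-k/p}(d_{2^{k+1}}-d_{2^{k+2}})$. By the triangle inequality, $(\sum_{i\ge l}b_i^p)^{1/p}\le d_l$. Writing $d_{2^{k+1}}$ as a telescoping series, we also get
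\[
\sum_ib_i=\sum_k2^{k(1-1/p)}(d_{2^{k+1}}-d_{2^{k+2}})\asymp\sum_k2^{k(1-1/p)}d_{2^{k+1}}=\infty .
\]
Choose $m_\nu$ with $\sum_{i\le m_\nu}b_i\ge\nu2^\nu$, and let $c_{\nu,i}=2^{-\nu}n_\nu^{1/p}b_i$. Take $n_\nu$ so large that $J_\nu^2/n_\nu\le2^{-\nu}$ and $n_\nu^{2/p}\ge m_\nu\log n_\nu$. Then $J_\nu\ge\nu n_\nu^{1/p}$, and \eqref{example} gives $\tilde\delta_p(l)\ll d_l$. It remains to multiply $X$ by a small constant.

\emph{Proof of} (b) \emph{when $\rho=\rho_1$.} For $\nu\ge2$, take
\[
m_\nu=2^\nu,\qquad c_{\nu,i}=\nu/\sqrt{m_\nu},\qquad n_\nu=\big\lceil\nu^pm_\nu^{1/(2\rho_1)}\big\rceil .
\]
The $\nu$-th term of \eqref{example} is at most $m_\nu^{-\gamma}\one_{\{m_\nu\ge l\}}$, so $\tilde\delta_p(l)\ll l^{-\gamma}$. We have $J_\nu=\nu\sqrt{m_\nu}$ and $\log n_\nu\asymp\nu$. Hence $\sigma<\infty$, $J_\nu/\sqrt{m_\nu\log n_\nu}\to\infty$, and $J_\nu\asymp n_\nu^{\rho_1}(\log n_\nu)^{1-p\rho_1}$. Since $\rho_1<1/2$, the claim follows.

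\emph{Proof of} (b) \emph{when $\rho=\rho_2$.} Let $X_j=\sum_{i\ge0}(i+1)^{-1/2-\gamma}\xi_{j-i}$. Then $\tilde\delta_p(l)\ll l^{-\gamma}$ and $\sum_{j\ge l}\delta_p(j)\ll l^{1/2-\gamma}$. Moreover
\[
\sigma^2m-\E S_m^2=2\sum_{k\ge1}\min(k,m)\,\E X_0X_k\ge2m\sum_{k\ge m}(k+1)^{-1/2-\gamma},
\]
so that $\sigma\sqrt m-\|S_m\|_2\ge cm^{1-\gamma}$ for some $c>0$. Let $K=\lceil m^{2\gamma-1}\log m\rceil$ and $n=Km$. Consider the seminorm
\[
\Lambda(x)=\Big(\frac1K\sum_{k=1}^K\big(S_{km}(x)-S_{(k-1)m}(x)\big)^2\Big)^{1/2}\le2\oS_n(x).
\]
It is $\sqrt{m/K}$-Lipschitz for the Euclidean norm. The covariance matrices of $X$ and $N$ have operator norm at most $\sigma^2$. By the Gaussian Poincar\'e inequality, $\Lambda(X)-\|S_m\|_2$ and $\Lambda(N)-\sigma\sqrt m$ are $O(\sqrt{m/K})=o(m^{1-\gamma})$ in $\mathbb L^2$. So, for every coupling,
\[
\oS_n(X-N)\ge cm^{1-\gamma}/4\asymp(n/\log n)^{\rho_2}
\]
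with probability tending to one.

\emph{Proof of} (b) \emph{for $\sigma=0$.} Let $X_j=\sum_{i\ge0}c_i\xi_{j-i}$, where $c_0+\cdots+c_i=(i+1)^{1/2-\gamma}$. Then $\tilde\delta_p(l)\ll l^{-\gamma}$, and $\sigma=|\sum c_i|=0$. But $S_n$ is Gaussian, with variance at least $\sum_{i\le n}i^{1-2\gamma}\asymp n^{2-2\gamma}$. \hfill$\square$

\section{Appendix}

\subsection{A Gaussian walk observed at predictable times}

Let $J=2^K$. We call a sequence of integers $0=T_0,T_1,\ldots,T_J$ \emph{regular} if
\begin{equation}\label{regular}
|T_k-T_j-10(k-j)|\le2\sqrt{k-j}\qquad(0\le j<k\le J).
\end{equation}
The \emph{cells} $(T_{j-1},T_j]$ then have lengths between $8$ and $12$. Comparing a Gaussian walk at time $T_j$ with the same walk at time $10j$ can give an error of order $J^{1/4}$. The next result provides another walk, for which the error is logarithmic.

\begin{Proposition}\label{walk}
Let $K\ge1$, and let $(\HH_i)_{i\ge0}$ be a filtration. For $i\ge1$, let $G_i$ be standard normal, $\HH_i$-measurable and independent of $\HH_{i-1}$. Let $T_0=0,T_1,\ldots,T_J$ be integer-valued, and assume that the variable $\mu_i$ and the events $\{T_j=i\}$ are $\HH_{i-1}$-measurable. Then, on an extension, there is a walk $(B_j)_{j\le J}$ with iid $\mathcal N(0,10)$ increments, independent of $\HH_0$, such that for all $x>0$
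\[
\P\Big((T_j)\text{ is regular},\ \max_{j\le J}\Big|\sum_{i=1}^{T_j}(G_i+\mu_i)-B_j\Big|>x\Big)\le2Je^{-cx^2/K^4}+\Big(\sum_i\E\mu_i^2\Big)^{1/2},
\]
where $c>0$ is an absolute constant.
\end{Proposition}

The proof combines a dyadic recursion, in the spirit of \cite{KMT}, with two classical facts. The first is that a stochastic integral with deterministic total covariance is Gaussian; see \cite{EMZ} for its use in coupling problems. The second is the triangular form of Helmert's orthonormal basis, a discrete analogue of the passage from a Brownian bridge to its driving Brownian motion.

Consider a vector of $\R^{T_J}$ given as a function of the regular sequence. We call it \emph{causal} if its $i$-th coordinate depends only on $\{T_1,\ldots,T_J\}\cap[1,i]$. We write $|\cdot|$ for the Euclidean norm, and $\one$ for the vector of ones.

\begin{Lemma}\label{vectors}
There are causal vectors $v_1,\ldots,v_J$ such that
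\[
\langle v_j,v_k\rangle=10\min(j,k),\qquad|v_j-\one_{[1,T_j]}|\le C(K+1)^2,
\]
where $C$ is an absolute constant.
\end{Lemma}

\noindent{\bf Proof.} Write $T=T_J$.

\emph{Step 1: the last vector.} We construct a causal vector $e$ such that
\begin{equation}\label{evector}
|e|^2=10J,\qquad e_T>0,\qquad|e-\one|\le C\sqrt{K+1}.
\end{equation}
Group the cells into $K+1$ consecutive pieces. The $k$-th piece has $J_k$ cells, where $J_k=2^{K-k}$ for $k\le K$ and $J_{K+1}=1$. Let $\nu_k$ be its length. Define $\lambda_1=0$ and
\[
10J_{k+1}\lambda_{k+1}=(1+\lambda_k)(10J_k-\nu_k)\qquad(1\le k\le K).
\]
Since $|10J_k-\nu_k|\le2\sqrt{J_k}\le2\sqrt{2J_{k+1}}$, induction gives $|\lambda_k|\le1/(2\sqrt{J_k})$.

For $k\le K$, let $e_i=\sqrt{1+\lambda_k}$ on the $k$-th piece. On the last cell let $e_i=0$, except for $e_T=\sqrt{10(1+\lambda_{K+1})}$. This vector is causal. By telescoping, $\sum_{k\le K}(1+\lambda_k)\nu_k=10(J-1)-10\lambda_{K+1}$, so $|e|^2=10J$. Finally, $|e-\one|^2\le\sum_{k\le K}\lambda_k^2\nu_k+C\le3K+C$.

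\emph{Step 2: Helmert bases.} Let $e\in\R^T$ satisfy $|e|^2=10J$, $e_T>0$ and $|e-\one|\le t$, where $t\ge1$. Put $r_i=|e\one_{[i,T]}|$. The vectors
\[
u_0(e)=\frac e{|e|},\qquad u_i(e)=\frac{r_{i+1}}{r_i}\one_{\{i\}}-\frac{e_i}{r_ir_{i+1}}\,e\one_{(i,T]}\qquad(1\le i<T)
\]
form an orthonormal basis. Let $e'$ satisfy the same conditions, and let $U$ be the orthogonal map that sends each $u_i(e')$ to $u_i(e)$. Then $Ue'=e$. We claim that
\begin{equation}\label{rotation}
|Uy-y|\le Ct\sqrt{\log T}\qquad\text{for every }y\in[0,1]^T.
\end{equation}
We have $|Uy-y|^2=\sum_i\langle y,u_i(e')-u_i(e)\rangle^2$. The term $i=0$ is $O(t^2)$, since $T\le12J$. The vectors with $i\ge1$ and $T-i<4t^2$ are supported on at most $5t^2$ coordinates. By Bessel's inequality, these indices contribute $O(t^2)$.

Now let $i\ge1$ and $k=T-i\ge4t^2$. Then $r_{i+1}\ge\sqrt k/2\ge1$. Write
\[
\langle y,u_i(e)\rangle=\frac{r_{i+1}}{r_i}(y_i-e_ic_i),\qquad c_i=\frac{\langle y,e\one_{(i,T]}\rangle}{r_{i+1}^2},
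\]
and let $\bar y_i$ be the mean of $y$ on $(i,T]$. We have $|c_i|\le2$. The identity $\big|\,a/|a|^2-b/|b|^2\big|=|a-b|/(|a||b|)$ gives $|c_i-\bar y_i|\le2t/\sqrt k$. Also $1-r_{i+1}/r_i\le|e_i|/r_i\le|e_i-1|+2/\sqrt k$. Therefore
\[
\big|\langle y,u_i(e)\rangle-(y_i-\bar y_i)\big|\le3|e_i-1|+4t/\sqrt k .
\]
The same bound holds for $e'$. Summing the squares proves \eqref{rotation}.

\emph{Step 3: induction on $K$.} We prove the lemma with the additional property that $v_J$ is the vector $e$ of Step 1. For $K=0$ this is \eqref{evector}. For $K\ge1$, both halves of the sequence are regular after translation. Let $v_j^-$ and $v_j^+$ be their vectors, and concatenate them:
\[
v_j'=(v_j^-,0),\qquad v'_{J/2+j}=(v_{J/2}^-,v_j^+)\qquad(1\le j\le J/2).
\]
These vectors are causal and have the required inner products. The vector $e'=v_J'$ satisfies \eqref{evector} with a larger constant. Set $v_j=Uv_j'$, so that $v_J=e$ and the inner products are unchanged. Since $U$ is an isometry,
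\[
|v_j-\one_{[1,T_j]}|\le|v_j'-\one_{[1,T_j]}|+|U\one_{[1,T_j]}-\one_{[1,T_j]}| .
\]
By \eqref{evector} and \eqref{rotation}, the maximal error thus increases by at most $CK$ from order $K-1$ to order $K$.

It remains to check that $v_j=\sum_i\langle v_j',u_i(e')\rangle u_i(e)$ is causal. The numbers $|e|^2=|e'|^2=10J$ and $\langle v_j',e'\rangle=10j$ are constants. So the coefficient of $u_0(e)$ is constant, and every sum over $(i,T]$ in the definitions is a constant minus a sum over $[1,i]$. Hence, for $i\ge1$, $\langle v_j',u_i(e')\rangle$ is a function of the first $i$ coordinates of $v_j'$ and $e'$. The $l$-th coordinate of $u_i(e)$ vanishes for $l<i$, and is otherwise a function of $e_1,\ldots,e_l$. This proves causality. \hfill$\square$

\medskip

\noindent{\bf Proof of Proposition \ref{walk}.} Encode $(T_j)$ by the word $w\in\{0,1\}^{12J}$ with $w_i=1$ if and only if $i\in\{T_1,\ldots,T_J\}$. Call a word regular if it encodes a regular sequence. Define $w'$ letter by letter: let $w_i'=w_i$ if $w_1'\cdots w_{i-1}'w_i$ is a prefix of a regular word, and $w_i'=1-w_i$ otherwise. Then $w'$ is regular, and $w_i'$ is $\HH_{i-1}$-measurable. The sequence $(T_j')$ encoded by $w'$ equals $(T_j)$ whenever the latter is regular.

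Apply Lemma \ref{vectors} to $(T_j')$, and extend the vectors by zeros to $\R^{12J}$. Their $i$-th coordinates are $\HH_{i-1}$-measurable.

Assume first that $\mu=0$, and set $B_j=\langle v_j,G\rangle$. For any vector $v$ with predictable coordinates,
\[
\E\big(\exp(\langle v,G\rangle-|v|^2/2)\mid\HH_0\big)=1 .
\]
Linear combinations of the $v_j$ have deterministic norms. So, given $\HH_0$, $(B_j)$ is centered Gaussian with covariance $10\min(j,k)$. Applied to multiples of $v_j-\one_{[1,T_j']}$, the same identity gives the tail bound $2e^{-cx^2/K^4}$ for each $j$.

In general, we may assume that $\sum\E\mu_i^2<\infty$. Define
\[
d\mathbb Q=\exp\Big(-\sum_{i\le12J}(\mu_iG_i+\mu_i^2/2)\Big)\,d\P .
\]
This is a probability measure, equal to $\P$ on $\HH_0$. Under $\mathbb Q$, the variables $G_i+\mu_i$ satisfy the assumptions made on the $G_i$. So the first case applies under $\mathbb Q$ to $\tilde B_j=\langle v_j,G+\mu\rangle$.

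The relative entropy of $\P$ with respect to $\mathbb Q$ is at most $\frac12\sum\E\mu_i^2$. By Pinsker's inequality, their total variation distance is at most $\epsilon=\frac12(\sum\E\mu_i^2)^{1/2}$. The error bound therefore holds for $\tilde B$ under $\P$, with an extra term $\epsilon$. Moreover, under $\P$, the conditional law of $\tilde B$ given $\HH_0$ is at expected total variation distance at most $\epsilon$ from the law of the Gaussian walk. A conditional maximal coupling gives a walk $B$ with that law, independent of $\HH_0$, such that $\P(B\ne\tilde B)\le\epsilon$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{BLW} I. Berkes, W. Liu and W. B. Wu, Koml\'os--Major--Tusn\'ady approximation under dependence. \emph{Ann. Probab.} 42 (2014), 794--817.

\bibitem{CDM} C. Cuny, J. Dedecker and F. Merlev\`ede, An alternative to the coupling of Berkes--Liu--Wu for strong approximations. arXiv:1707.07957.

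\bibitem{CDM2} C. Cuny, J. Dedecker and F. Merlev\`ede, On the Koml\'os, Major and Tusn\'ady strong approximation for some classes of random iterates. arXiv:1706.08282.

\bibitem{EMZ} R. Eldan, D. Mikulincer and A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding. arXiv:1806.09087.

\bibitem{Go} M. I. Gordin, The central limit theorem for stationary processes. \emph{Soviet Math. Dokl.} 10 (1969), 1174--1176.

\bibitem{KW} S. Karmakar and W. B. Wu, Optimal Gaussian approximation for multiple time series. arXiv:2001.10164.

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, An approximation of partial sums of independent RV's and the sample DF, I and II. \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975), 111--131, and 34 (1976), 33--58. See also P. Major, ibid. 35 (1976), 213--220.

\bibitem{LW} X. Li and W. B. Wu, Sharp dependence conditions for Koml\'os--Major--Tusn\'ady approximation of stationary processes. arXiv:2612.25775.

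\bibitem{MW} M. Maxwell and M. Woodroofe, Central limit theorems for additive functionals of Markov chains. \emph{Ann. Probab.} 28 (2000), 713--724.

\bibitem{PUW} M. Peligrad, S. Utev and W. B. Wu, A maximal $\mathbb L_p$-inequality for stationary sequences and its applications. \emph{Proc. Amer. Math. Soc.} 135 (2007), 541--550.

\bibitem{RY} D. Revuz and M. Yor, \emph{Continuous Martingales and Brownian Motion}, third edition. Springer, 1999.

\bibitem{Wu05} W. B. Wu, Nonlinear system theory: another look at dependence. \emph{Proc. Natl. Acad. Sci. USA} 102 (2005), 14150--14154.

\end{thebibliography}

\end{document}
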